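\documentclass[10pt, a4paper]{article}
\usepackage{amssymb,amsmath,amsthm,geometry}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bO}{\mathbf{O}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PSU}{PSU}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\disc}{disc}
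\renewcommand{\labelenumi}{\textup{\roman{enumi})}}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{rema}[theo]{\sc Remark}

\title{Finite groups of Lie type of polylogarithmic rank\\ are Galois groups over $\Q$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that there is an absolute constant $C$ such that, for every prime power $q$, every finite simple group of Lie type over $\F_q$ of rank at least $(\log 2q)^C$ is the Galois group of a regular extension of $\Q(t)$. This includes characteristic $2$ and both types of even-dimensional orthogonal groups. It holds also for the simply connected groups, and in particular for the spin groups. The Galois representations that we use occur in the cohomology of hyperplane sections of a local system on $\PP^1\times\PP^1$. Their dimension is controlled by the size of three auxiliary primes, which we bound by means of the recently announced zero-free half-plane for Hecke $L$-functions.
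\end{abstract}

\section{Introduction}\label{sec:intro}

To realize a given group of Lie type over $\F_q$, $q=\ell^k$, as a Galois group over $\Q$, one needs more than a Galois representation with large image. The field of definition of the image must be exactly $\F_q$. The invariant form must be of the prescribed type. The multiplier, the determinant and the spinor norm must be trivial.

Automorphic constructions give large images in fixed rank, but only partial control of these invariants. Khare, Larsen and Savin \cite{KLS,KLS2} fix $\ell$ and obtain infinitely many unspecified exponents $k$. Arias-de-Reyna, Dieulefait, Shin and Wiese \cite{ADSW} fix $k$ and obtain a set of primes $\ell$ of positive density. For even-dimensional orthogonal groups, Zenteno \cite{Ze17,Ze19} shows that at least one of $\mathrm{P}\Omega$, $\mathrm{PSO}$, $\mathrm{PO}$ and $\mathrm{PGO}$ occurs for infinitely many unspecified fields.

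Geometric constructions can prescribe the field if the rank is large. The theorems of Thompson and V\"olklein \cite{TV} and of Dettweiler and Reiter \cite{DR00} on symplectic and orthogonal groups need a rank of about the size of $q$; see also \cite[Chapter III]{MM}. For odd $q>3$ the group $\SL_n(\F_q)$ occurs when $n>8\phi(q-1)+11$, by \cite{DR23}. Smaller ranks are known for special fields. For instance, Zywina \cite{Zy} treats several series of orthogonal groups over prime fields, and Nesterov \cite{Ne} treats certain groups $\PSL_n$ and $\PSU_n$ over the field generated by the $N$-th roots of unity, with $n\equiv-2 \bmod N-1$.

In this paper we control all these invariants, for every $q$ and every classical type, in a rank which is polynomial in $\log q$.

\begin{theo}\label{main}
There is an absolute constant $C$ with the following property. Let $q$ be a prime power and $n\ge(\log 2q)^C$. Then each of the groups
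\[
\SL_n(\F_q),\quad \SU_n(\F_q),\quad \Sp_n(\F_q)\ (n \text{ even}),\quad \Spin^{\pm}_n(\F_q)\ (n\text{ even}),\quad \Spin_n(\F_q)\ (nq\text{ odd})
\]
is the Galois group of a regular extension of $\Q(t)$.
\end{theo}

Here $\Spin_n^\pm(\F_q)=\Omega_n^\pm(\F_q)$ if $q$ is even. Taking quotients and applying Hilbert's irreducibility theorem, we obtain:

\begin{coro}
Every finite simple group of Lie type over $\F_q$ of rank at least $(\log 2q)^C$ is a Galois group over $\Q$, and over every number field.
\end{coro}

More precisely, in Definition \ref{adm} we introduce a number $\nu(q)$, which measures the size of three primes modulo which $\ell$ has a suitable order. Most of the paper is devoted to the following statement.

\begin{theo}\label{alg}
There is an absolute constant $C_0$ such that the conclusion of Theorem \ref{main} holds for all $n\ge C_0\,\nu(q)^{16}$.
\end{theo}

Theorem \ref{main} follows from this and from the bound $\nu(q)\le(\log 2q)^{O(1)}$ of Section \ref{sec:primes}. That bound uses the zero-free half-plane of \cite{OA}, which is extended to all number fields in \cite{CT,Liu}. These works are recent preprints, and they are used nowhere else in the paper. The proof of Theorem \ref{alg} relies only on published results, one of which \cite{GS} depends on the classification of finite simple groups.

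The proof has three ingredients. First, a small prime $N$ will usually give a field $\F_\ell(\zeta_N)$ much larger than $\F_q$. We come back down to $\F_q$ by using a metacyclic cover of the line, whose traces are Gauss periods (Section \ref{sec:meta}). Second, we pull this cover back by a variable rational function, tensor it with the cohomology of a fixed family of curves, and take parabolic cohomology (Section \ref{sec:fam}). No quadratic twist is varied, so this works in characteristic $2$. As in \cite{Ze17}, we determine the image by going through Aschbacher's classes (Sections \ref{sec:I} and \ref{sec:II}). Third, the remaining obstructions in Galois cohomology depend only on the $1$-jet of the rational function at finitely many fixed points. We remove them by choosing its values at five of these points (Section \ref{sec:III}).

Several ideas come from earlier work. Dihedral covers were used as input for the middle convolution in \cite{DR00,Det}, and Lemma \ref{det} follows Dettweiler's treatment of determinants in \cite{Det}. Hyperplane sections of perverse sheaves were studied by Brylinski \cite{Br} and Katz \cite{Ka}. Twists of elliptic surfaces were used to produce large orthogonal images by Hall \cite{Ha} and Zywina \cite{Zy}.

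\subsection*{Notation}
We fix $q=\ell^k$. As in \cite{KL}, the letters $\bL$, $\bU$, $\bS$, $\bO$ denote the linear, unitary, symplectic and orthogonal cases. We put $\F=\F_{q^2}$ in case $\bU$ and $\F=\F_q$ otherwise, and $\cO$ is the ring of Witt vectors of $\F$. We fix an embedding $\overline\Q\subset\C$ and compute geometric monodromy topologically. The \emph{drop} of a linear map $\gamma$ is $\rk(\gamma-1)$. Euler's function is $\phi$. All implied constants are absolute.

\section{Preliminaries on classical groups}\label{sec:groups}

Let $V$ be an $\F$-vector space of dimension $n>10$. According to the case, it carries no form, or a non-degenerate hermitian, alternating or quadratic form. We write $\Omega$ for $\SL(V)$, $\SU(V)$, $\Sp(V)$ or $\Omega(V)$. This group is perfect. If $G$ lies between $\Omega$ and the isometry group, then every non-scalar normal subgroup of $G$ contains $\Omega$.

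\begin{theo}[Aschbacher \cite{As}; see {\cite[Theorem 1.2.1]{KL}}]\label{asch}
Let $G$ be a group of isometries of $V$ which does not contain $\Omega$. Then one of the following holds:
\begin{itemize}
\item[$\cC_1$:] $G$ is reducible;
\item[$\cC_2,\cC_3$:] $G$ permutes the summands of a non-trivial direct sum decomposition of $V\otimes\overline\F$;
\item[$\cC_4,\cC_7$:] $G$ preserves a non-trivial tensor decomposition of $V\otimes\overline\F$, either into two factors, or into factors of equal dimension which it may permute;
\item[$\cC_6$:] $G$ normalizes an absolutely irreducible group of symplectic type;
\item[$\cC_5$:] up to scalars, $G$ is defined over a proper subfield of $\F$;
\item[$\cC_8$:] in case $\bL$, $G$ preserves a non-degenerate bilinear or hermitian form up to scalars; or, in case $\bS$ with $\ell=2$, $G$ preserves a quadratic form whose polar form is the given one;
\item[$\mathcal S$:] none of the above holds, the projective image of $G$ is almost simple, and the last term of the derived series of $G$ is absolutely irreducible.
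\end{itemize}
\end{theo}

\begin{theo}[Guralnick--Saxl {\cite[Theorem 7.1]{GS}}]\label{gs}
Let $G$ be of class $\mathcal S$. Suppose that $V$ is not the fully deleted permutation module of an alternating socle. Then every eigenspace of a non-scalar element of $G$ on $V\otimes\overline\F$ has codimension greater than $\sqrt n/2$.
\end{theo}

In case $\bO$ with $\ell$ odd, $\Omega$ is the common kernel of the determinant and the spinor norm. An involution equal to $-1$ on $\Delta$ and to $1$ on $\Delta^\perp$ has as its spinor norm the Gram determinant $\det\Delta$.

For a symmetric bilinear space of dimension $2m$ we put $\disc=(-1)^m\det$, modulo squares. Suppose that $\ell=2$ and that $V$ is the reduction of an even unimodular $\cO$-lattice $\widetilde V$, with quadratic form $\langle v,v\rangle/2$. Then $V$ has plus type if $\disc\widetilde V$ is trivial. Otherwise $\disc\widetilde V$ is the class of the unramified quadratic extension and $V$ has minus type. The group $\Omega$ consists of the isometries of even drop. The reduction of an isometry of $\widetilde V$ lies in $\Omega$ if and only if that isometry has determinant $1$.

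\section{Parabolic cohomology}\label{sec:par}

A reference for this section is \cite{DW}. Let $\cE$ be a local system over a field on $U=\PP^1(\C)\setminus S$, with local monodromies $\gamma_P$ for $P\in S$, and let $j:U\to\PP^1$ be the inclusion. The \emph{conductor} $c(\cE)$ is the sum of the drops of the $\gamma_P$. The parabolic cohomology is
\[
H(\cE)=\im\big(H^1_c(U,\cE)\to H^1(U,\cE)\big)=H^1(\PP^1,j_*\cE).
\]
It consists of the classes of the cocycles $z$ with $z(\gamma_P)\in\im(\gamma_P-1)$ for all $P$. Its dual is $H(\cE^\vee)(1)$. A perfect symmetric (resp.\ antisymmetric) pairing on $\cE$ induces a perfect antisymmetric (resp.\ symmetric) pairing on $H(\cE)$.

We call $P$ \emph{full} if $\gamma_P-1$ is invertible. If there is a full puncture, then $\cE$ has no invariants and no coinvariants, and
\begin{equation}\label{dim}
\dim H(\cE)=c(\cE)-2\rk\cE .
\end{equation}

\begin{lemm}\label{lift}
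Let $\widetilde\cE$ be a local system of free $\cO$-modules with reduction $\cE$. Suppose that it has a full puncture and that every $\gamma_P-1$ has torsion-free cokernel. Then $H(\widetilde\cE)$ is free and its reduction is $H(\cE)$.
\end{lemm}

\begin{proof}
Each class has a unique cocycle which vanishes at the full puncture $P_0$. So the parabolic cohomology is the kernel of the map from $\bigoplus_{P\ne P_0}\im(\gamma_P-1)$ to the fibre given by the product relation. The source commutes with reduction, and the map is onto because there are no coinvariants.
\end{proof}

Let $\DD$ be a disc with no puncture on its boundary and with a full puncture outside. We denote by $\Delta=\Delta(\DD)$ the space of classes in $H(\cE)$ which vanish on $U\setminus\DD$.

\begin{lemm}\label{disc}
\begin{enumerate}
\item $\Delta$ is the image of the compactly supported cohomology of $U\cap\DD$. It is isomorphic to the space of parabolic cocycles of $\pi_1(U\cap\DD)$ which vanish on the boundary loop.
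\item Suppose that $\cE$ has a perfect pairing as above. Then $\Delta^\perp$ is the image of the compactly supported cohomology of the outside. The spaces $\Delta/(\Delta\cap\Delta^\perp)$ and $\Delta^\perp/(\Delta\cap\Delta^\perp)$ are the parabolic cohomology of the inside and of the outside, with their pairings.
\item A braid supported in $\DD$, lifted to $\cE$ as the identity outside $\DD$, acts trivially on $H(\cE)/\Delta$. If the boundary monodromy $\gamma$ commutes with the monodromy of $U\cap\DD$, then the full twist acts on $\Delta$ by $\gamma^{\pm1}$.
\item If $\DD$ contains two punctures, with commuting monodromies $\alpha$ and $\beta$, then $\Delta\cong\im(\alpha-1)\cap\im(\beta-1)$. If $\alpha=\beta$, then the half twist acts on $\Delta$ by $-\beta^{\pm1}$.
\item Suppose that $\DD$ contains $m$ full punctures with the same monodromy $\beta$. Let $\sigma_1,\dots,\sigma_{m-1}$ be the standard half twists and put $\Delta_i=\im(\sigma_i-1)$. Then the $\Delta_i$ are linearly independent, and $\sigma_{i+1}-1$ is injective on $\Delta_i$.
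\end{enumerate}
\end{lemm}

\begin{proof}
There are no invariants outside $\DD$, so the sequence
\[
0\to H^1_c(\DD,j_*\cE)\to H^1(\PP^1,j_*\cE)\to H^1(\PP^1\setminus\DD,j_*\cE)
\]
is exact. This gives i). By duality $\Delta^\perp$ is the kernel of restriction to the inside. Exchanging the inside and the outside then gives ii).

A braid supported in $\DD$ does not change restrictions to the outside, and the full twist conjugates $\pi_1(U\cap\DD)$ by the boundary loop. This gives iii).

Write $z_i$ for the value of a cocycle on the $i$-th loop in $\DD$. In iv) the boundary condition is $z_1+\alpha z_2=0$. When all the monodromies equal $\beta$, the element $\sigma_i$ or its inverse acts by
\[
(z_i,z_{i+1})\mapsto\big((1-\beta)z_i+\beta z_{i+1},\,z_i\big).
\]
In v), the space $\Delta_i$ consists of the cocycles supported on the indices $i$, $i+1$ with $z_i+\beta z_{i+1}=0$. The remaining assertions follow from these formulas.
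\end{proof}

\section{Metacyclic representations}\label{sec:meta}

\begin{defi}\label{adm}
Let $m\in\{1,k,2k\}$. A prime $N$ is \emph{$m$-admissible} if:
\begin{enumerate}
\item $N\equiv1\bmod4$, $N\nmid q^2-1$, and $\ell$ is a non-zero square modulo $N$;
\item the order of $\ell$ modulo $N$ is $m$ times an odd squarefree integer.
\end{enumerate}
Let $N_m$ be the least $m$-admissible prime, and put $\nu(q)=\max(N_1,N_k,N_{2k})$.
\end{defi}

These primes are produced in Section \ref{sec:primes}. We choose an integer $M\le\nu(q)^2$ and a subgroup $K\subset(\Z/M)^\times$ as follows.
\[
\begin{array}{l|l|l}
\text{case}&M&K\\ \hline
\bL,\ k\text{ odd}&N_k&\langle q\rangle\\
\bL,\ k\text{ even}&N_kN_1&\langle q\rangle\\
\bU&N_{2k}&\langle q^2\rangle\\
\bS,\bO\text{ with $k$ odd and }q\not\equiv1\bmod 4\ \ (\text{the \emph{split} case})&N_k&\langle q,-1\rangle\\
\bS,\bO\text{ otherwise}\ \ (\text{the \emph{non-split} case})&N_{2k}&\langle q\rangle
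\end{array}
\]
Then $K=H$ in cases $\bL,\bU$, and $K=H\times\{\pm1\}$ in cases $\bS,\bO$. Here $H$ is cyclic of odd squarefree order $h$. Put $w=|K|$. For a primitive $M$-th root of unity $\zeta$, put
\[
\Sigma_\zeta=\{1\}\cup\{\zeta^b:b\in K\}.
\]

\begin{lemm}\label{K}
\begin{enumerate}
\item The order of $\ell$ in $(\Z/M)^\times/K$ is $[\F:\F_\ell]$.
\item $\Sigma_\zeta$ contains no coset of a non-trivial subgroup of $\mu_M$.
\item In case $\bL$ we have $-1\notin\langle\ell\rangle$. In case $\bU$ we have $-q\in K$.
\item The only roots of unity in $E=\Q(\mu_M)^K$ are $\pm1$.
\end{enumerate}
\end{lemm}

\begin{proof}
Part i) is read off from the table. A coset of $\mu_N$, with $N$ a prime factor of $M$, contains an element of order prime to $N$. So it can lie in $\Sigma_\zeta$ only if it equals $\mu_N$, with $M=N$ and $K=(\Z/N)^\times$. But $K$ consists of squares, which proves ii).

In case $\bL$, the order of $\ell$ is odd modulo one prime factor of $M$. In case $\bU$ we have $-q=q^{h+1}$. This proves iii). Part iv) holds because $q^2\in K$ and $q^2-1$ is prime to $M$.
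\end{proof}

By Lemma \ref{K} i), the polynomial $\prod_{b\in K}(X-\zeta^b)$ has coefficients in $\cO$. Let $W$ be the quotient of $\cO[X]$ by it. The group $K$ acts on this \'etale algebra by $X\mapsto X^b$ and makes it a Galois algebra. Hence $W$ is free of rank one over $\cO[K]$. The cyclic group $\langle X\rangle$ of order $M$ acts on $W$ by multiplication.

In cases $\bS$ and $\bO$, let $\tau$ be the automorphism given by $-1\in K$, and let $Z=W^H$. The quadratic \'etale algebra $Z$ is split if and only if $q\in H$, that is, in the split case. We now define a cyclic group $\Theta$ acting on $W$ and, in these two cases, a form on $W$.
\begin{itemize}
\item In cases $\bL$ and $\bU$, put $\Theta=K$.
\item In case $\bO$, and in case $\bS$ with $\ell=2$, put $\Theta=K$ and $\langle v,v'\rangle=\Tr(v\,\tau v')$. This form is symmetric.
\item In case $\bS$ with $\ell$ odd, choose units $u,\vartheta\in Z$ with $u\,\tau u=-1$ and $\tau\vartheta=-\vartheta$. The operator $v\mapsto u\,\tau v$ has square $-1$. Let $\Theta$ be generated by $H$ and this operator, and put $\langle v,v'\rangle=\Tr(\vartheta v\,\tau v')$. This form is alternating.
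\end{itemize}
Let $\Gamma=\langle X\rangle\rtimes\Theta$. The forms are perfect and $\Gamma$-invariant. The reduction of $W$ is absolutely irreducible, because $\Theta$ permutes transitively the $w$ distinct characters of $\langle X\rangle$ which occur in it. In cases $\bL$ and $\bU$, the representation $W$ is induced from $\langle X\rangle$ after extending scalars, and its character takes values in $E$. In case $\bU$, Lemma \ref{K} iii) shows that the dual of its reduction is its conjugate over $\F_q$.

The symmetric form is the tensor product of the norm form of $Z$ with the trace form of $W^\tau$, which has odd rank $h$. So $\disc W$ is the class of $Z$. If $\ell$ is odd, then $\det W=-\disc W$. If $\ell=2$, then $-3$ is a square in $\cO$ exactly when $k$ is even. The definition of the split case therefore gives
\begin{equation}\label{nonsq}
\det W\text{ is a non-square if $\ell$ is odd},\qquad -3\disc W\text{ is a non-square if $\ell=2$}.
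\end{equation}

\begin{prop}\label{seed}
There are a finite set $D_\cB\subset\A^1(\overline\Q)$ and a lisse $\cO$-sheaf $\cB$ on $\PP^1_\Q\setminus D_\cB$, with fibre $W$ and local monodromies $\beta_s$, such that:
\begin{enumerate}
\item The arithmetic monodromy lies in $\pm\Gamma$, and the reduction of the geometric monodromy is absolutely irreducible.
\item Up to conjugation of each entry, $(\beta_0,\beta_1,\beta_2)$ is
\[
\begin{array}{ll}
(\tau,-\tau,-1)\ \text{ in case $\bO$, $\ell$ odd};\quad&(1,-1,-1)\ \text{ in cases $\bL,\bU,\bS$, $\ell$ odd};\\
(\tau,\tau,1)\ \text{ in cases $\bS,\bO$, $\ell=2$};&(1,1,1)\ \text{ in cases $\bL,\bU$, $\ell=2$}.
\end{array}
\]
All other $\beta_s$ have odd order, except for two of order $4$ in case $\bS$ with $\ell$ odd. There is a point $s_*$ at which $\beta_{s_*}$ generates $\langle X\rangle$. In particular $s_*$ is full.
\item Every $\beta_s-1$ has torsion-free cokernel.
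\item $|D_\cB|=O(M^3)$, and $c=c(\cB)$ is $O(M^4)$ and prime to $h$.
\end{enumerate}
\end{prop}

\begin{proof}
For every $j\ge3$ there is a regular $\Z/j$-extension $R_j$ of $\Q(y)$ which is totally ramified at the primitive $j$-th roots of unity and unramified elsewhere \cite[\S4.2]{Se}. Put $R_2=\Q(y,\sqrt{y(y-1)})$. Let $R$ be the compositum of the $R_j$, where $j$ runs over the orders of the Sylow subgroups of $\Theta$. It is a regular $\Theta$-extension with $O(M)$ branch points, so its genus is $O(M^2)$. By Riemann--Roch, $R/\Q(y)$ has a primitive element $z$ which is a function of degree $O(M^2)$.

The difference of two distinct conjugates of $z$ is non-constant. So, after adding a suitable rational number to $z$, the sets
\[
Z_\theta=\{P:\theta(z)(P)\text{ is a primitive $M$-th root of unity}\},\qquad\theta\in\Theta,
\]
are pairwise disjoint. We may also assume that $\theta(z)$ is unramified on $Z_\theta$, and that no point of $Z_\theta$ lies over $0,1,2,\infty$ or a branch point of $R$.

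Pull back $R_M$ by each $\theta(z)$. The resulting extensions of $R$ are totally ramified on disjoint sets. Their compositum is therefore regular over $\Q(y)$, with group $\langle X\rangle\wr\Theta$. The map $(x_\theta)\mapsto\prod\theta(x_\theta)$ on the base group makes $\Gamma$ a quotient of this group. Over a branch point of $R$, the inertia group meets the base group trivially. Since the base group is an induced module, that inertia group is conjugate into $\Theta$. At each of the other $O(M^3)$ branch points, inertia is one factor of the base group and maps onto $\langle X\rangle$.

Let $\cB$ be the resulting sheaf, twisted by the character of $\sqrt{(y-1)(y-2)}$ if $\ell$ is odd. Parts i) and ii) are clear. Part iii) holds for elements of $K$ because $W$ is free over $\cO[K]$, and the other $\beta_s$ have order prime to $\ell$.

Finally, let $p$ be a prime factor of $h$. The branch points of $R_p$ contribute $(p-1)^2w/p$ to $c$. This is prime to $p$ because $h$ is squarefree. Every other drop is divisible by $p$.
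\end{proof}

\section{The families of representations}\label{sec:fam}

\subsection{An auxiliary family of curves}

Put $r=2$ if $\ell$ is odd and $r=4$ if $\ell=2$.

\begin{lemm}\label{aux}
For every $e\ge300$ there are a finite set $D_\cA\subset\A^1(\overline\Q)$ and a smooth family of curves over $\PP^1_\Q\setminus D_\cA$, whose first cohomology $\cA$ with coefficients in $\cO$ has rank $r$ and the following properties.
\begin{enumerate}
\item The reduction of the geometric monodromy is absolutely irreducible, and $c(\cA)=e$.
\item There is a full puncture. For every local monodromy $\alpha_a$, the cokernel of $\alpha_a-1$ is torsion-free.
\item There are seven rational points $a_1,\dots,a_7$ at which the local monodromies are mutually conjugate transvections.
\item If $\ell=2$, there is a rational point $a_0$ such that $\alpha_{a_0}$ has characteristic polynomial $T^2-T+1$ on a unimodular plane and is trivial on its complement.
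\end{enumerate}
\end{lemm}

\begin{proof}
We start with the family $v^2=F(z)-x$. For odd $\ell$ take $F=z^3-3z$. There are nodal fibres at $x=\pm2$, whose monodromies generate $\SL_2(\Z)$. At infinity the characteristic polynomial is $T^2-T+1$. The conductor is $4$.

For $\ell=2$ take $F=10z^6-24z^5-15z^4+40z^3$, so that $F'=60z^2(z^2-1)(z-2)$. There are irreducible nodal fibres at $x=11,-21,-48$ and a cuspidal fibre at $x=0$. At infinity the characteristic polynomial is $T^4+T^2+1$. The conductor is $9$. The monodromy modulo $2$ is the geometric Galois group $S_6$ of $F(z)-x$, acting on its absolutely irreducible module of dimension $4$.

In both cases infinity is a full puncture. Let $x_0$ be a nodal value. We pull back by $\xi=x_0+\lambda\xi_1/\xi_2$, where $\xi_1,\xi_2\in\Q[x]$ are coprime of the same degree and $\xi_2$ is squarefree. We take $\xi_1$ with rational roots, all simple except for $j$ of them, which have multiplicity $2$ if $\ell$ is odd and $3$ if $\ell=2$.

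For all but finitely many $\lambda\in\Q$, the map $\xi$ is unramified over the other singular values and $\xi(\infty)$ is not singular. The line has no non-trivial cover branched at a single point, so the pull-back has the same geometric monodromy. If $\ell=2$, we choose $\lambda$ so that $\xi$ has a rational zero.

The new conductor is $4\deg\xi-j$ if $\ell$ is odd and $9\deg\xi-2j$ if $\ell=2$. It equals $e$ for some $j\le8$ and $\deg\xi\ge31$. This leaves at least seven simple roots of $\xi_1$.
\end{proof}

\subsection{Construction}

Let $I$ be one of the sets of at most two pairs $(a,s)\in D_\cA\times D_\cB$ listed in \S\ref{sec:choice}. We call its elements \emph{base points}. Put $D=rw|D_\cB|$, and let
\begin{equation}\label{dlarge}
d\ge2(|D_\cA|+D)+10 .
\end{equation}
Let $\Lambda$ be the $\Q$-vector space of pairs $(f,g)$ of binary forms of degree $d$ such that $f(a)=s\,g(a)$ for $(a,s)\in I$. We regard it as an affine space. Let $B=B_I\subset\Lambda$ be the open set where:
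\begin{itemize}
\item $f$ and $g$ have no common zero;
\item $f-sg$ is squarefree for all $s\in D_\cB$;
\item $f(a)\ne s\,g(a)$ for all $(a,s)\in(D_\cA\times D_\cB)\setminus I$.
\end{itemize}
For $(f,g)\in B$ put $\varphi=f/g$ and $U=\PP^1\setminus(D_\cA\cup\varphi^{-1}D_\cB)$. Let $\widetilde\cE=\cA\otimes\varphi^*\cB$, a sheaf on $U$, and let $\cE$ be its reduction. The punctures form a finite \'etale scheme over $B$. Therefore the Tate twists
\[
V=V_I=H(\cE)(1),\qquad \widetilde V=\widetilde V_I=H(\widetilde\cE)(1)
\]
are representations of $\pi_1(B)$. We denote by $G\subset G^{\rm ar}$ the geometric and arithmetic monodromy groups of $V$.

The sheaf $\cA$ has an alternating pairing with values in $\cO(-1)$. Hence in cases $\bS$ and $\bO$ the cup product gives a perfect form on $V$, which $G^{\rm ar}$ preserves with multiplier $1$. In case $\bU$, the dual of the $G^{\rm ar}$-module $V$ is its conjugate over $\F_q$.

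A form of degree $d$ can be prescribed arbitrarily along any divisor of degree at most $d+1$. By \eqref{dlarge}, the conditions that we impose at different points are therefore independent. It follows that the geometric components of $\Lambda\setminus B$ are the hypersurfaces below. At a general point of each of them the degeneration takes place in one small disc $\DD$. We describe the meridians by Lemma \ref{disc}, which applies both over $\F$ and over $\cO[1/\ell]$.
\begin{itemize}
\item[$(T_s)$] The form $f-sg$ has a double root $x\notin D_\cA$. The meridian is a half twist. It acts on $\Delta=\cA_x\otimes\im(\beta_s-1)$ by $-1\otimes\beta_s^{\pm1}$.
\item[$(N)$] The forms $f,g$ have a common root outside $D_\cA$. The disc contains one puncture for each $s\in D_\cB$, and its boundary monodromy is trivial. The meridian is the full twist, so it is unipotent.
\item[$(X_{a,s})$] We have $f(a)=s\,g(a)$, where $a\in D_\cA$ does not occur in $I$. The meridian is the full twist of two punctures. It acts on $\Delta=\im(\alpha_a-1)\otimes\im(\beta_s-1)$ by $(\alpha_a\otimes\beta_s)^{\pm1}$.
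\item[$(P_a)$] For $(a,s)\in I$, one of the two hyperplanes $g(a)=0$ and $f'(a)=s\,g'(a)$.
\end{itemize}
Each of these discs contains at most $|D_\cB|$ punctures. Since $\Lambda(\C)$ is simply connected, we conclude that
\begin{equation}\label{gen}
G\text{ is generated by elements of drop at most }D.
\end{equation}
Let $\gamma_*\in G$ be a meridian of $(X_{a_1,s_*})$. It is semisimple of order $M$ and has drop $w$. Its set of eigenvalues is some $\Sigma_\zeta$, and every eigenvalue other than $1$ is simple.

\subsection{Choice of the parameters}\label{sec:choice}

By \eqref{dim} we have $\dim V_\emptyset=we+rcd-2rw$. A general point of $(X_{a,s})$ is a point of $B_{I\cup\{(a,s)\}}$. So in cases $\bS$ and $\bO$, Lemma \ref{disc} ii) gives an isometry
\begin{equation}\label{perp}
V_{I\cup\{(a,s)\}}\cong\Delta^\perp/(\Delta\cap\Delta^\perp),\qquad \Delta\subset V_I .
\end{equation}
We use the following sets $I$. The last column is the loss $\iota=\dim V_\emptyset-\dim V_I$.
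\[
\begin{array}{l|l|l}
\text{case}&I&\iota\\ \hline
\bL,\ \bU,\text{ and $\bS$ with $\ell$ odd}&\emptyset&0\\
\bS,\ \ell=2&\{(a_6,0)\}&2h\\
\bO,\ \ell\text{ odd},\ n\text{ odd}&\{(a_6,0)\}&h\\
\bO,\ \ell\text{ odd},\ n\text{ even}&\{(a_6,0),(a_7,0)\}\ \text{ or }\ \{(a_6,0),(a_7,1)\}&2h\\
\bO,\ \ell=2&\emptyset\ \text{ or }\ \{(a_0,0)\}&0\text{ or }2h
\end{array}
\]
Let us check the last column.
\begin{itemize}
\item For odd $\ell$, each base point has a meridian which acts by $-1$ on a space $\Delta$ of dimension $h$. So $\Delta$ is non-degenerate and the loss is $h$.
\item For $(a_0,0)$, the meridian acts on $\Delta$ with characteristic polynomial $(T^2+T+1)^h$. So $\Delta$ is non-degenerate and the loss is $2h$.
\item For $\ell=2$ and $(a_6,0)$, the involution $\alpha_{a_6}\otimes\tau$ makes the fibre of $\cE$ a free $\F[\Z/2]$-module. Its drop is $rh$, and it replaces two punctures with drops $2h$ and $rh$.
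\end{itemize}

Recall that $h$ is prime to $rc$ and that $r$ is even. Given $n$ of the appropriate parity, we can therefore solve
\[
n=we+rcd-2rw-\iota,\qquad 300\le e<300+rc .
\]
In the last row of the table we do this for $I=\emptyset$, and we use the pair $(e+1,d)$ for $I=\{(a_0,0)\}$. The numbers $c$, $e$, $|D_\cA|$ and $D$ are all $O(M^4)$. So \eqref{dlarge} holds if $n\ge C_0M^8$ with $C_0$ large enough. We assume this from now on. In particular $\dim V=n>4w^2$.

Lemma \ref{lift} shows that $\widetilde V_I$ is a lattice lifting $V_I$ when $I=\emptyset$. The same is true when $I=\{(a_0,0)\}$. Indeed, $\alpha_{a_0}\otimes\tau-1$ is invertible on one direct summand and equals $1\otimes(\tau-1)$ on the other.

\section{Study of the images I (geometric cases)}\label{sec:I}

In this section we exclude the classes $\cC_1,\cC_2,\cC_3,\cC_4,\cC_6$ and $\cC_7$. The arguments do not use the form on $V$. All varieties are taken over $\C$.

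\subsection{Reducible cases}

Put $Y=(\PP^1\setminus D_\cA)\times(\PP^1\setminus D_\cB)$, and let $\mathcal F$ be the reduction of $\cA\boxtimes\cB$. It is an absolutely irreducible local system on $Y$. The curve $U$ is the curve $f(x)=y\,g(x)$ in $Y$, and $\cE=\mathcal F|_U$.

\begin{lemm}\label{fixed}
The group $\pi_1(B(\C))$ has no non-zero invariants on $H^1(U,\cE)$ or on $H^1(U,\cE^\vee)$.
\end{lemm}

\begin{proof}
Let $\mathcal V\subset Y\times\Lambda$ be the incidence variety, which is a vector bundle over $Y$. Let $\mathcal U$ be its part over $B$. Since $H^0(U,\cE)=0$, the Leray spectral sequence identifies the invariants with $H^1(\mathcal U,\mathcal F)$.

By the K\"unneth formula, $H^1(\mathcal V,\mathcal F)=H^1(Y,\mathcal F)=0$. The Gysin sequence then embeds $H^1(\mathcal U,\mathcal F)$ in $\bigoplus_{\mathcal Z} H^0(\mathcal Z,\mathcal F)$, where $\mathcal Z$ runs over the components of the smooth locus of the divisor $\mathcal V\setminus\mathcal U$.

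Each $\mathcal Z$ dominates a component of $\Lambda\setminus B$. So it contains a dense open subset of a component of the curve $f(x)=y\,g(x)$, for a general $(f,g)$ in that hypersurface. Such a component is a vertical line or a graph. In either case it crosses $y=s_*$ transversally at a point with $x\notin D_\cA$. This is a full puncture, so $H^0(\mathcal Z,\mathcal F)=0$. The same argument applies to $\mathcal F^\vee$.
\end{proof}

We use the following theorem of Brylinski \cite[\S5]{Br}. On a projective space of dimension at least $2$, the Radon transform of a perverse sheaf has constant perverse cohomology in non-zero degrees. In degree zero it induces an equivalence between the perverse sheaves on the space and those on its dual, both taken modulo constant sheaves. The proof uses only Artin's vanishing theorem and the cohomology of projective spaces, so it is valid for any field of coefficients.

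\begin{prop}\label{irr}
$G$ is absolutely irreducible on $V$.
\end{prop}

\begin{proof}
We may replace $\F$ by any finite extension. The linear system $\Lambda$ contains the product of $\prod_{(a,s)\in I}(x-a)$ with the complete system of bidegree $(d-|I|,1)$. So it embeds $Y$ as a locally closed subvariety of a projective space. The intermediate extension of $\mathcal F[2]$ is a simple perverse sheaf on that space.

Up to a shift, its restriction to a general hyperplane is the intermediate extension of $\cE[1]$. Hence the degree zero part of its Radon transform is generically the local system $V$. By Brylinski's theorem, $V$ has at most one non-trivial composition factor. By Lemma \ref{fixed} and duality, $V$ has no trivial submodule and no trivial quotient. So $V$ is irreducible.
\end{proof}

\subsection{Imprimitive and field extension cases}

Suppose that $G$ permutes the summands of $V\otimes\overline\F=\bigoplus V_j$. By Proposition \ref{irr} they have the same dimension.

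Put $m=D+2$. By \eqref{dlarge} there is a point of $\Lambda$ at which $f-s_*g$ has a root of multiplicity $m$ outside $D_\cA$ and nothing else degenerates. Near that point the $m$ roots take all configurations. So $G$ contains elements $\sigma_1,\dots,\sigma_{m-1}$ as in Lemma \ref{disc} v), with $\beta=1\otimes\beta_{s_*}$.

Each $\sigma_i^2$ has order $M$, and its set of eigenvalues is some $\Sigma_\zeta$. If it had a cycle of length $j>1$ on the summands, this set would contain a coset of $\mu_j$. By Lemma \ref{K} ii), $\sigma_i^2$ therefore preserves every summand.

The map $\sigma_i+1$ is invertible on $\Delta_i$, so $\Delta_i=\im(\sigma_i^2-1)$. Thus some summand $V_j$ contains a non-zero vector $v_1\in\Delta_1$. The vectors $v_{i+1}=(\sigma_{i+1}^2-1)v_i$ lie in $V_j\cap\Delta_{i+1}$. They are non-zero and linearly independent by Lemma \ref{disc} v). Hence $\dim V_j>D$.

An element which moves a summand has drop at least $\dim V_j$. By \eqref{gen}, $G$ fixes every summand, so there is only one.

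\subsection{Tensor product and tensor induced cases}

If $x_1$ is non-scalar, then $x_1\otimes x_2$ has drop at least $\dim V_2$ on $V_1\otimes V_2$. This is seen by triangularizing $x_2$.

Suppose that $\gamma_*=x_1\otimes x_2$ on $V_1\otimes V_2$, where $2\le\dim V_1\le\dim V_2$. Since $\gamma_*$ has a simple eigenvalue, $x_1$ is non-scalar. Then $w\ge\sqrt n$, which is false.

Suppose that $G$ permutes the factors of $V_1\otimes\dots\otimes V_j$, all of the same dimension, with $j\ge2$. Every non-scalar element of $\bigotimes\GL(V_i)$ has drop at least $\sqrt n$. So $\gamma_*$ moves some factor $V_i$. Take a non-scalar $x\in\GL(V_i)$. The commutator $[\gamma_*,x]$ is a non-scalar element of $\bigotimes\GL(V_i)$ with drop at most $2w<\sqrt n$. This is a contradiction.

\subsection{Extraspecial cases}

Suppose that $G$ normalizes an absolutely irreducible group $R$ of symplectic type. Every non-central element of $R$ is conjugate to a non-trivial scalar multiple of itself. Hence every element of $R$ other than $1$ has drop at least $n/2$. The commutators $[\gamma_*,x]$ with $x\in R$ have drop at most $2w$, so they are trivial. Then $\gamma_*$ is scalar, which is false.

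\section{Study of the images II (remaining cases)}\label{sec:II}

\subsection{The invariant forms}\label{sec:forms}

In case $\bU$, the $G^{\rm ar}$-module $V$ is absolutely irreducible and conjugate self-dual. So it has an invariant hermitian form. For odd $\ell$, the form on $V$ is alternating in case $\bS$ and symmetric in case $\bO$.

Let $\ell=2$, in case $\bS$ or $\bO$, and let $I$ be $\emptyset$ or $\{(a_0,0)\}$. Then $\widetilde V_I$ is a unimodular symmetric lattice. The vectors $v\in V_I$ with $\langle v,v\rangle=0$ form an invariant subspace of codimension at most one. By Proposition \ref{irr} the lattice is even. So $V_I$ carries the $G^{\rm ar}$-invariant quadratic form $Q=\langle v,v\rangle/2$. In case $\bS$, it follows from \eqref{perp} that the form on $V$ is alternating.

\begin{prop}\label{types}
In case $\bO$ with $n$ even, the two choices of \S\ref{sec:choice} give quadratic spaces of opposite types.
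\end{prop}

\begin{proof}
Let $\ell$ be odd. Consider $(X_{a_i,s})$ with $1\le i\le7$ and $s\in\{0,1\}$. On the disc $\DD$, the local system $\varphi^*\cB$ is the orthogonal sum of a constant system and of $W^{\beta_s=-1}$ tensored with a sign character. Therefore $\Delta$ is isometric to the reduction of $W^{\beta_s=-1}$, with its form multiplied by a non-zero constant. This constant does not depend on $s$. By Lemma \ref{aux} iii) it does not depend on $i$ either. For $s=0$ and $s=1$ we obtain the two eigenspaces of $\tau$. So by \eqref{nonsq}:
\begin{equation}\label{twoclasses}
\text{the spaces $\Delta$ for $s=0$ and $s=1$ have odd dimension $h$ and different determinants}
\end{equation}
modulo squares. The proposition now follows from \eqref{perp}.

Let $\ell=2$, and work over $\cO[1/2]$. For $I=\emptyset$ we may compute $\disc\widetilde V$ at any point of $B(\C)$. Take $\varphi(x)=\varphi_1((x-x_1)/\varepsilon)$, with $\varphi_1$ and $x_1$ general and $\varepsilon$ small. All of $\varphi^{-1}D_\cB$ lies in a small disc around $x_1$. The system $\cA$ is constant inside this disc, and $\varphi^*\cB$ is constant outside. By Lemma \ref{disc} ii), $\widetilde V_\emptyset$ is Witt equivalent to
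\[
\big(H(\cA)\otimes W\big)\perp\big(\cA_{x_1}\otimes H(\varphi_1^*\cB)\big).
\]
The second summand is a tensor product of symplectic spaces, so it is hyperbolic. Since $\dim H(\cA)=e-2r$, we get $\disc\widetilde V_\emptyset=(\disc W)^e$.

For the second choice, $e$ is replaced by $e+1$ and we split off the space $\Delta$ of $(X_{a_0,0})$. This space has an isometry of order $3$ without fixed vectors. So it is an orthogonal sum of $h$ planes of discriminant $-3$. The discriminant becomes $-3(\disc W)^{e+1}$. By \eqref{nonsq} this differs from $(\disc W)^e$.
\end{proof}

\subsection{Subfield and classical cases}

Suppose that $V^\sigma$ or $(V^\sigma)^\vee$ is isomorphic to $V\otimes\eta$. Here $\sigma$ is the automorphism $x\mapsto x^{\ell^j}$ of $\F$, and $\eta$ is a character of $G$. The eigenvalue $1$ of $\gamma_*$ has multiplicity greater than $n/2$, so $\eta(\gamma_*)=1$. Comparing the other eigenvalues gives $\ell^j\in K$ or $-\ell^j\in K$, respectively. By Lemma \ref{K} i) and iii), this excludes $\cC_5$ in all cases and $\cC_8$ in case $\bL$. The other instance of $\cC_8$ is excluded by the next result.

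\begin{prop}
In case $\bS$ with $\ell=2$, the group $G$ preserves no quadratic form on $V$ whose polar form is the given one.
\end{prop}

\begin{proof}
Let $T$ be the meridian of $(X_{a_6,0})$ acting on $V_\emptyset$, and let $\Delta\subset V_\emptyset$ be the corresponding subspace. We have $\dim\Delta=h$ and $\iota=2h$. So \eqref{perp} shows that $\Delta\subset\Delta^\perp$ and $V=\Delta^\perp/\Delta$.

We first show that $Q$ is non-zero on $\Delta$. On $\widetilde V_\emptyset$ the element $T$ has determinant $(-1)^h=-1$. So $\im(T-1)\subset\Delta$ has odd dimension. The bilinear form
\[
\big((T-1)v,\,(T-1)v'\big)\mapsto\langle v,(T-1)v'\rangle
\]
on $\im(T-1)$ is non-degenerate, and its restriction to the diagonal is $Q$. In odd dimension it cannot be alternating. Hence $Q|_\Delta\ne0$.

Let $U$ be the curve attached to a point of $B_I$. We identify it with the outside of the disc. The lattice $H^1_c(U,\widetilde\cE)$ reduces to $H^1_c(U,\cE)$, which maps onto $\Delta^\perp$. The cup product on this lattice is pulled back from $\widetilde V_\emptyset$, so it is even. It is also invariant under $\pi_1(B_I(\C))$. Therefore the pull-back $Q_c$ of $Q$ to $H^1_c(U,\cE)$ is invariant under $\pi_1(B_I(\C))$.

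Suppose that $Q'$ is an invariant quadratic form on $V$ with the given polar form. Then $Q_c+Q'$ is the square of an invariant linear form on $H^1_c(U,\cE)$. Such a linear form is an invariant element of $H^1(U,\cE^\vee)$, so it vanishes by Lemma \ref{fixed}. Thus $Q_c$ factors through $V$, and $Q|_\Delta=0$. This is a contradiction.
\end{proof}

\subsection{Almost simple cases}

Suppose that $G$ is of class $\mathcal S$. The element $\gamma_*$ has drop $w<\sqrt n/2$. By Theorem \ref{gs}, $V$ is the fully deleted permutation module of $A_j$, where $j=n+1$ or $n+2$. So $\gamma_*=\lambda\pi$, with $\lambda$ a scalar and $\pi\in S_j$ of order $M$.

The permutation $\pi$ has more than two cycles, and one of them has a length $i>1$ dividing $M$. So every element of $\mu_i$ is an eigenvalue of $\pi$ on $V$. Then $\lambda\mu_i\subset\Sigma_\zeta$, which contradicts Lemma \ref{K} ii).

\subsection{Conclusion}

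All the alternatives in Theorem \ref{asch} have been excluded, which proves:

\begin{theo}\label{big}
The geometric monodromy group $G$ contains $\Omega$, and $G^{\rm ar}$ consists of isometries.
\end{theo}

\section{Study of the images III (arithmetic monodromy)}\label{sec:III}

\begin{lemm}\label{det}
In cases $\bL$ and $\bU$ we have $\det G^{\rm ar}\subset\{\pm1\}$.
\end{lemm}

\begin{proof}
By Hilbert's irreducibility theorem, it is enough to consider the Galois representation $\widetilde V$ at a rational point of $B$. For almost all primes $p$, the reduction of $\widetilde\cE$ modulo $p$ is pure of weight $1$ and has traces in $E$. By the trace formula, the characteristic polynomial of Frobenius on $H^1_c$ has coefficients in $E$. By \cite{De}, the parabolic cohomology is the part of weight $2$, and the rest has smaller weight. So its characteristic polynomial also has coefficients in $E$.

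Thus $\det\widetilde V$ is an $E$-rational character of $\mathrm{Gal}(\overline\Q/\Q)$ of weight $0$. An $E$-rational $\ell$-adic character is locally algebraic \cite{He}. Over $\Q$ it is therefore a power of the cyclotomic character times a character of finite order. The power is zero because the weight is zero. We conclude by Lemma \ref{K} iv).
\end{proof}

Hence $G=G^{\rm ar}=\Omega$ in case $\bS$, and in cases $\bL,\bU$ with $\ell=2$. In the other cases $\Omega$ is the kernel of a homomorphism $\psi:G^{\rm ar}\to A$, namely:
\begin{itemize}
\item in cases $\bL,\bU$ with $\ell$ odd, $A=\Z/2$ and $\psi$ is the determinant;
\item in case $\bO$ with $\ell=2$, $A=\Z/2$ and $\psi$ is the determinant on $\widetilde V$;
\item in case $\bO$ with $\ell$ odd, $A=(\Z/2)^2$ and $\psi$ is the determinant together with the spinor norm.
\end{itemize}
We shall restrict the family to an affine subspace on which $\psi$ is trivial.

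Let $J:\Lambda\to\Lambda_0$ be the surjective linear map which records the values of $f,g,f',g'$ along $D_\cA$. It is defined over $\Q$. The hyperplanes $(X_{a,s})$ and $(P_a)$ are pulled back from $\Lambda_0$, while $(T_s)$ and $(N)$ dominate $\Lambda_0$.

\begin{lemm}\label{fibre}
For $\lambda$ in a dense open subset of $\Lambda_0$, the geometric monodromy of $V$ on $B\cap J^{-1}(\lambda)$ contains $\Omega$.
\end{lemm}

\begin{proof}
Over a dense open subset of $\Lambda_0$, the map $J|_B$ is a topological fibration. So the monodromy of a general fibre is normal in $G$. It contains a meridian of $(T_{s_*})$, which is not scalar.
\end{proof}

For $1\le i\le5$ put
\[
t_i=\frac{f(a_i)}{2g(a_i)-f(a_i)} .
\]
As coordinates on $\Lambda_0$ at $a_i$ we use $t_i$, $2g(a_i)-f(a_i)$, $f'(a_i)$ and $g'(a_i)$. The conditions $\varphi(a_i)=0$ and $\varphi(a_i)=1$ become $t_i=0$ and $t_i=1$. We fix general rational values of all the coordinates other than $t_1,\dots,t_5$. In particular $\varphi(a_i)\ne2$.

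\subsection{Determinant and spinor norm}\label{sec:psi}

\begin{lemm}\label{unram}
The character $\psi$ is trivial on the meridians of $(N)$, of $(T_s)$, and of $(X_{a_i,s})$ for $1\le i\le5$ and $s\notin\{0,1,2\}$. Let $\psi_0$ and $\psi_1$ be its values on meridians of $t_i=0$ and $t_i=1$. They do not depend on $i$, and they generate $A$.
\end{lemm}

\begin{proof}
If $\ell=2$, we compute in characteristic zero. The meridian of $(N)$ is unipotent. For $s\notin\{0,1,2\}$, the meridian of $(X_{a_i,s})$ has odd order. So $\psi$ is trivial on both.

Let $T$ be a meridian of $(T_s)$. Its determinant is the $r$-th power of $\pm\det\beta_s^{\pm1}$. We have $\det\beta_s=\pm1$, by Lemma \ref{K} iv) or by orthogonality. So $\det T=1$.

It remains to find the spinor norm of $T$ in case $\bO$ with $\ell$ odd. If $\beta_s$ is an involution, then $T$ is unipotent. Otherwise $\beta_s$ has odd order. Then $V=\Delta\perp\Delta^\perp$, and an odd power of $T$ is $-1$ on $\Delta$ and $1$ on $\Delta^\perp$. Moreover
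\begin{equation}\label{tensor}
\Delta=\cA_x\otimes H^1_c(\DD,j_*\varphi^*\cB\otimes\F)
\end{equation}
is a tensor product of two symplectic spaces. So it is hyperbolic, of dimension divisible by $4$, and $\det\Delta$ is a square.

For the last assertion, the meridian of $t_i=1$ has determinant $(-1)^h=-1$. This suffices when $A=\Z/2$. When $A=(\Z/2)^2$ we use \eqref{twoclasses}.
\end{proof}

We regard $\psi$ as an element of $A\otimes\Q(B)^\times$. By Lemma \ref{unram} it is pulled back from $\Lambda_0$. On the space of the $t_i$ it has the form
\[
\psi=\psi_0\otimes\Big(b_0\prod_{i=1}^5t_i\Big)+\psi_1\otimes\Big(b_1\prod_{i=1}^5(1-t_i)\Big),\qquad b_0,b_1\in\Q^\times .
\]
For every $b\in\Q^\times$, the conic $bx^2+y^2=1$ has infinitely many rational points. So the pair $(t,1-t)$ can be given the square classes $(b,1)$, or $(1,b)$, for infinitely many $t\in\Q$. Let $u,v\in\Q^\times$, and choose $t_1,\dots,t_5$ so that the pairs $(t_i,1-t_i)$ have the square classes
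\begin{equation}\label{classes}
(b_0,1),\quad(1,b_1),\quad(u,1),\quad(v,1),\quad(uv,1).
\end{equation}
Then $\psi$ is trivial on the fibre of $J$, whatever $u$ and $v$ are.

\subsection{The spin cover}\label{sec:spin}

Now consider case $\bO$ with $\ell$ odd. In the Clifford algebra of $V\otimes\overline\F$, the vectors of square $1$ generate a double cover of the orthogonal group. Its restriction to $\Omega$ is $\Spin(V)$. Pulling this cover back to $\pi_1(B)$ gives a class $\omega\in\Br(B)[2]$.

\begin{lemm}
The class $\omega$ is unramified along $(N)$, along $(T_s)$, and along $(X_{a_i,s})$ for $1\le i\le5$ and $s\notin\{0,1,2\}$.
\end{lemm}

\begin{proof}
Let $G_I\subset G_D$ be the images in $G^{\rm ar}$ of the inertia and decomposition groups of the divisor. It is enough to lift $G_I$ isomorphically to a normal subgroup of the double cover of $G_D$, since the class is then inflated from $G_D/G_I$. This is automatic if $G_I$ has odd order.

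By the proof of Lemma \ref{unram}, only $(T_s)$ with $\beta_s$ of odd order remains. There $G_I$ is the product of a group of odd order with the involution $\epsilon$ which is $-1$ on $\Delta$ and $1$ on $\Delta^\perp$. A lift of $\epsilon$ is the product of an orthonormal basis of $\Delta\otimes\overline\F$. It has order $2$, because $4$ divides $\dim\Delta$. Conjugation by a lift of $\gamma\in G_D$ multiplies it by $\det(\gamma|_\Delta)$.

The space $\Delta$ is the space of vanishing cycles at the double root $x$. The sheaf $\cA$ is lisse at $x$, so the decomposition \eqref{tensor} is equivariant for the decomposition group, up to our Tate twist. Hence $\gamma|_\Delta$ is the tensor product of two symplectic similitudes with inverse multipliers. Its determinant is $1$.
\end{proof}

By purity and homotopy invariance of the Brauer group, $\omega$ is pulled back from the complement in $\Lambda_0$ of the remaining hyperplanes. Fix $t_1,t_2$ as in \eqref{classes}. We obtain a class in $H^2((\A^1_\Q\setminus\{0,1\})^3,\Z/2)$, with coordinates $t_3,t_4,t_5$.

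The cohomology of this variety is a free module over $H^*(\Q,\Z/2)$. A basis is given by the products which contain, for each $i$, at most one of the Kummer classes of $t_i$ and $1-t_i$. So at a rational point where all the $1-t_i$ are squares,
\[
\omega=\omega_0+\sum_i(t_i,c_i)+\sum_{i<j}\varepsilon_{ij}(t_i,t_j).
\]
Here $\omega_0\in\Br(\Q)[2]$, $c_i\in\Q^\times$ and $\varepsilon_{ij}\in\Z/2$ are constants, and the brackets denote quaternion algebras.

Restrict the class to a small torus around $t_i=t_j=0$. This shows that $(-1)^{\varepsilon_{ij}}$ is the commutator of lifts of the two meridians. These meridians are involutions whose $-1$-eigenspaces come from disjoint discs. So the eigenspaces are orthogonal, and both have odd dimension $h$. The lifts therefore anticommute, and $\varepsilon_{ij}=1$.

Substituting \eqref{classes} and using $(x,x)=(x,-1)$, we find
\[
\omega=(u,v)+(u,c')+(v,c'')+\omega_0=(uc'',vc')+\omega_0',
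\]
where $c'$, $c''$ and $\omega_0'$ do not depend on $u$ and $v$. Every element of $\Br(\Q)[2]$ is the class of a quaternion algebra. So we can choose $u,v$ such that $\omega$ vanishes on the fibre of $J$.

\subsection{Proof of Theorem \ref{alg}}

Let $n\ge C_0\nu(q)^{16}$, so that $n\ge C_0M^8$. Choose the parameters as in \S\ref{sec:choice}. In the even-dimensional orthogonal case, use Proposition \ref{types} to select the type.

In case $\bS$, and in cases $\bL,\bU$ with $\ell=2$, put $B'=B$. In the other cases, each choice of a $t_i$ in \S\ref{sec:psi} and \S\ref{sec:spin} can be made in infinitely many ways. So the rational points $\lambda\in\Lambda_0$ obtained there are Zariski dense. Choose one to which Lemma \ref{fibre} applies, and put $B'=B\cap J^{-1}(\lambda)$.

In all cases $B'$ is open in an affine space over $\Q$, and both monodromy groups of $V$ on $B'$ equal $\Omega$. This gives a regular $\Omega$-extension of $\Q(B')$.

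In case $\bO$ with $\ell$ odd, the vanishing of $\omega$ lets us lift the representation of the absolute Galois group of $\Q(B')$ to $\Spin(V)$. That group is perfect, so no proper subgroup of it maps onto $\Omega$. Hence the lift is geometrically surjective.

By Bertini's theorem, restriction to a general rational line gives a regular extension of $\Q(t)$ with the same group. \qed

\section{Existence of small admissible primes}\label{sec:primes}

The analytic input is the following result. The generalized Riemann hypothesis would of course also suffice.

\begin{theo}[{\cite[Theorem 1.2]{OA}}; see also \cite{CT,Liu}]\label{zero}
Let $\delta=10^{-6}$, and let $F$ be a cyclotomic field containing $\mu_{12}$. Then the $L$-function of a finite-order Hecke character of $F$ has no zero with real part greater than $1-\delta$.
\end{theo}

\begin{prop}\label{small}
There is an absolute constant $C_1$ such that $\nu(q)\le(\log2q)^{C_1}$ for all $q$.
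\end{prop}

\begin{proof}
We sieve by splitting conditions, as in Hooley's work \cite{Ho}. Fix a smooth function $\eta\ge0$ of integral $1$, supported in $[1,2]$. Give each prime $N$ the weight $\eta(N/x)\log N$.

Let $24\mid j\mid L$. Denote by $\theta(L,j)$ the total weight of the primes $N\equiv1\bmod L$ modulo which $\ell$ is a non-zero $j$-th power. These are the primes which split completely in $F=\Q(\mu_L,\ell^{1/j})$. By Kummer theory $[F:\Q]=\phi(L)j/\varepsilon$, where $\varepsilon=2$ if $\ell\mid L$ and $\varepsilon=1$ otherwise. The root discriminant of $F$ is at most $L^2\ell$.

The function $\zeta_F$ is a product of Hecke $L$-functions of $\Q(\mu_L)$, so Theorem \ref{zero} applies to it. It has $O([F:\Q]\log(L\ell(|T|+2)))$ non-trivial zeros with imaginary part in $[T,T+1]$. Apply the explicit formula with the weight $\eta$, discard the prime powers and the ramified primes, and divide by $[F:\Q]$. This gives
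\begin{equation}\label{cheb}
\theta(L,j)=\frac{\varepsilon x}{\phi(L)j}+O\big(x^{1-\delta}\log(L\ell)\big).
\end{equation}
See \cite{FSW} for a general Chebotarev theorem of this kind.

Let $m\in\{1,k,2k\}$. Let $\mathcal P$ be the set of primes $N$ such that:
\begin{itemize}
\item $N\equiv1\bmod24m$, and $(N-1)/24m$ is prime to $6m$;
\item $\ell$ is a non-zero $24$-th power modulo $N$, but is not a $24p$-th power for any prime $p\mid m$.
\end{itemize}
For $N\in\mathcal P$, the order of $\ell$ modulo $N$ is $m$ times a divisor of $(N-1)/24m$. So $N$ is $m$-admissible provided that $(N-1)/24m$ is squarefree and $N\nmid q^2-1$.

By \eqref{cheb}, the weight of $\mathcal P$ is
\[
\sum_{a\mid6m}\ \sum_{b\mid m}\mu(a)\mu(b)\,\theta(24ma,24b)=\kappa x+O\big(m^2x^{1-\delta}\log 2q\big),
\]
where
\[
\kappa=\frac{\varepsilon}{24\,\phi(24m)}\prod_{p\mid6m}\Big(1-\frac1p\Big)\prod_{p\mid m}\Big(1-\frac1p\Big)\gg m^{-3}.
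\]
We now remove the unwanted primes.
\begin{itemize}
\item Let $p\nmid6m$ be a prime with $p\le x^{\delta/2}$. Replace $24ma$ by $24map^2$ in the sum above. This shows that the $N\in\mathcal P$ with $p^2\mid N-1$ have weight at most $2\kappa x/(p(p-1))+O(m^2x^{1-\delta}\log qx)$. Since $p\ge5$, the main terms add up to at most $\kappa x/2$.
\item The $N$ such that $p^2\mid N-1$ for some $p>x^{\delta/2}$ have weight $O(x^{1-\delta/2}\log x)$.
\item The prime factors of $q^2-1$ have weight $O(\log q)$.
\end{itemize}
So the $m$-admissible primes in $[x,2x]$ have weight at least
\[
\kappa x/2-O\big(m^2x^{1-\delta/2}\log qx\big).
\]
Since $m=O(\log q)$, this is positive when $x$ is a sufficiently large fixed power of $\log2q$.
\end{proof}

Theorem \ref{main} follows from Theorem \ref{alg} and Proposition \ref{small}.

\begin{rema}
We have not tried to optimize the exponents. The method does not reach groups of bounded rank, such as $\PSL_2(\F_q)$ or the exceptional groups, and the inverse Galois problem for these remains open for general $q$. The dimension of $V$ is at least the order of the root of unity used to produce $\F_q$, and that order cannot stay bounded as $q$ varies.
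\end{rema}

\end{document}
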